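# Least Squares Is Nearly Minimax on Every 0/1 Polytope: Localized Gaussian Widths Beyond Ellipses

Claude

*Autonomous unpublished manuscript*

**Abstract.** The localized Gaussian width bounds the error of least squares over a convex set, but this bound can exceed the minimax risk by a power of the dimension. We identify the gap for every compact convex set, up to a cubed logarithm: it is the oscillation of the Gaussian process over pairs of nearby extreme points. To the same accuracy, the critical radius is given by an averaged Kolmogorov width. The oscillation is small when the vertices are integer points. Consequently, on every polytope with vertices in $\{0,1\}^n$, least squares is minimax up to a factor of order $\log^3 n+\sigma\sqrt{\log n}$ at noise level $\sigma$, and the second term is sharp. We deduce near-optimality of isotonic regression on every partial order, of total variation denoising on every graph, and of empirical risk minimization over the convex hull of any class of indicator functions.

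## 1 Introduction

Suppose that we observe
$$y=\theta^*+\sigma g,\qquad g\sim N(0,I_n),\tag{1}$$
where $\theta^*$ lies in a known closed convex set $K\subset\mathbb R^n$. The least squares estimator (LSE) $\hat\theta$ is the Euclidean projection of $y$ onto $K$. Its error is controlled by localized Gaussian widths of $K$ [4]. Wei, Fang and Wainwright [28] related these widths to Kolmogorov widths and metric entropy when $K$ is an ellipse. Under a regularity condition they concluded that the LSE is minimax optimal, and they proposed carrying the approach to other sets.

For a general convex set, the minimax risk is determined by local entropy [16], and the LSE can be worse by a power of $n$ [4]. Failures are known for rich function classes [3], for multivariate convex regression [11], and for $\ell_p$ balls with $1<p<2$ [1, 21]. Yet the LSE is optimal up to logarithms for other classes that are just as large, including isotonic regression on grids of any dimension [7] and several classes built from sets [6, 10]. These positive results compute an upper bound and a lower bound for the class at hand and find that they agree. Prasadan and Neykov [21] give necessary and sufficient conditions for optimality, stated in terms of the localized widths themselves. Recent work supplies new representations of the Gaussian width [18] and instance-specific rates for particular sets [25]. It has remained unclear which feature of a set separates the two behaviors.

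In this paper we show that the extreme points are responsible. Let $\delta_*$ be the critical radius of the localized Gaussian width and let $\mathfrak M$ be the minimax risk. Let $\omega$ be the Gaussian width of the differences of extreme points that are within distance of order $\sqrt{\mathfrak M}$. We prove that
$$\mathfrak M+\sigma\omega\ \lesssim\ \delta_*^2\ \lesssim\ L^3\,\mathfrak M+\sigma\omega,$$
where $L$ is logarithmic in $n$ and in $\operatorname{diam}(K)/\sigma$. The term $\omega$ can often be bounded without computing any rate. If the vertices are integer points, then a short difference of vertices is sparse, and the bound takes one line. This gives near-optimality of the LSE for all 0/1 polytopes at once, although their minimax rates are unknown in general.

The closest earlier result is the geometric lemma of Milman and Szarek [15]. It bounds the localized width of the convex hull of a finite set by its cardinality and its global covering number, with a polylogarithmic loss. Proposition 1 below is a version of it that uses only local entropy and produces an approximating subspace. Its proof combines Maurey's empirical method [20], the majorizing measure theorem [26], Ruzsa's covering argument [27], and $K$-convexity, which we use in the manner of Milman and Pisier (see [19, Ch. 9]). In statistics, Zhang [29] combined a Kolmogorov subspace with least squares to obtain a nearly minimax estimator for linear images of the $\ell_1$ ball. Zhivotovskiy and Hanneke [30] used local entropy to analyze binary classes themselves. We treat the unmodified LSE on convex hulls that may have exponentially many vertices.

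### 1.1 Some motivating examples

**Example 1 (Isotonic regression).** Given a partial order on $\{1,\dots,n\}$, the monotone vectors in $[0,1]^n$ form the convex hull of the indicators of up-sets. Near-optimality of the LSE is known for chains, grids and nearly uniform random designs [5, 6, 7]. An irregular design in $\mathbb R^d$ can induce a very different order.

**Example 2 (Total variation denoising).** Given a graph, take $K=\{\theta:\sum_{i\sim j}|\theta_i-\theta_j|\le V\}$. Matching upper and lower bounds are known for special graphs, such as grids [9, 24] and trees of bounded degree [17].

**Example 3 (Convex combinations of classifiers).** Let $\mathcal F$ be the convex hull of a class of indicator functions, as in boosting. On any $n$ design points it restricts to a 0/1 polytope. For general function classes, the best excess risk under misspecification can be polynomially larger than the well-specified minimax risk [23]. We show that this cannot happen for $\mathcal F$.

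### 1.2 Organization

Section 2 collects the tools. Section 3 states the results on widths, and Section 4 gives their consequences for estimation. Section 5 proves the results on widths. The appendices prove the statistical consequences.

## 2 Background

We write $\|\cdot\|$ for the Euclidean norm, $\mathbb B(r)$ for the closed ball of radius $r$ about the origin, and $\Pi_E$ for the orthogonal projection onto a subspace $E$. The letters $c,C$ denote positive universal constants that may change between occurrences. We set $\ell=\log(en)$.

### 2.1 Gaussian width

For a bounded set $S$, let $h_S(g)=\sup_{x\in S}\langle g,x\rangle$ and $\mathcal G(S)=\mathbb E h_S(g)$. The width is additive under Minkowski sums and is unchanged by taking convex hulls. A set is $u$-separated if its points are at pairwise distances greater than $u$. We write $M(u,S)$ for the largest size of a $u$-separated subset of $S$. We use five known facts.

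**(F1) Sudakov–Fernique inequality** [12]. If $A,A'$ are linear maps with $\|Ax\|\le\|A'x\|$ for all $x$, then $\mathcal G(AS)\le\mathcal G(A'S)$.

**(F2) Second moment.** If $S=-S$, then $\sup_{x\in S}\|x\|\le\sqrt{\pi/2}\,\mathcal G(S)$. The Gaussian Poincaré inequality then gives $\mathbb E h_S(g)^2\le3\,\mathcal G(S)^2$.

**(F3) Dudley's bound** [12]. We have $\mathcal G(S)\le C\int_0^{\operatorname{diam}S}\sqrt{\log M(u,S)}\,du$.

**(F4) Majorizing measures** [26]. Suppose $0\in S=-S$ and $|S|\le2^{2^J}$, with $J\ge1$. Then there are sets $S_j\subset S$ with $|S_j|\le2^{2^j}$ and maps $\pi_j:S\to S_j$, with $\pi_0=0$ and $\pi_J$ the identity, such that
$$\sum_{j=1}^J2^{j/2}\|\pi_j(s)-\pi_{j-1}(s)\|\le C\,\mathcal G(S)\qquad\text{for all }s\in S.$$
To obtain this form, take nearest-point maps onto an admissible sequence of subsets. Replace $S_J$ by $S$ and $S_0$ by $\{0\}$. The second change is harmless by (F2).

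**(F5) Pisier's $K$-convexity bound** [19, Ch. 2]. Let $|||\cdot|||$ be a norm on $\mathbb R^m$, let $g\sim N(0,I_m)$, and let $F:\mathbb R^m\to\mathbb R^m$ be measurable with $|||F|||\le1$. Then $A=\mathbb E[F(g)g^\top]$ satisfies $\big(\mathbb E|||Ag|||^2\big)^{1/2}\le C\log(em)$.

### 2.2 Kolmogorov width

The Kolmogorov $m$-width of $K$ is the smallest possible radius of $\Pi_{E^\perp}K$ over subspaces $E$ of dimension at most $m$. We measure the residual set by its Gaussian width instead, and define
$$\overline{\mathcal W}_m(K)=\min_{\dim E\le m}\mathcal G(\Pi_{E^\perp}K),\qquad \Psi(K,\sigma)=\min_{0\le m\le n}\big\{\sigma^2m+2\sigma\,\overline{\mathcal W}_m(K)\big\}.\tag{2}$$
For an ellipse with squared semi-axes $\mu_1\ge\mu_2\ge\cdots$, the averaged width $\overline{\mathcal W}_m$ is of order $(\sum_{j>m}\mu_j)^{1/2}$. Thus $\Psi$ makes the same trade-off as the upper bound in [28, Thm. 1].

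### 2.3 Minimax risk

Let $\mathfrak M=\mathfrak M(K,\sigma)=\inf_{\tilde\theta}\sup_{\theta^*\in K}\mathbb E\|\tilde\theta-\theta^*\|^2$ in model (1), and let $D=\operatorname{diam}K$. A two-point bound and the estimator $y$ give
$$c\min\{\sigma,D\}^2\le\mathfrak M\le n\sigma^2.\tag{3}$$
We define the *minimax radius* and the *effective dimension* by
$$\varepsilon=\max\{\sigma,\,26\sqrt{\mathfrak M}\},\qquad k=\varepsilon^2/\sigma^2.\tag{4}$$
Then $1\le k\le676n$. If $D\ge\sigma$, then $\varepsilon^2\le C\mathfrak M$.

## 3 Main results

Throughout this section $K$ is compact and convex, and $B=K-K$.

### 3.1 Localized Gaussian width

The set $B\cap\mathbb B(\delta)$ contains $(K-\theta^*)\cap\mathbb B(\delta)$ for every $\theta^*\in K$. The ratio $\mathcal G(B\cap\mathbb B(\delta))/\delta$ is continuous and non-increasing in $\delta$. So if $D>0$, there is a unique *critical radius* $\delta_*>0$ satisfying
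$$\sigma\,\mathcal G\big(B\cap\mathbb B(\delta_*)\big)=\delta_*^2.\tag{5}$$
For a set $T$ with $\operatorname{conv}T=K$, such as the set of extreme points, define the *oscillation*
$$\omega_T(\rho)=\mathcal G\big((T-T)\cap\mathbb B(\rho)\big).$$
Here we localize before taking the convex hull, whereas (5) localizes afterwards.

### 3.2 Upper and lower bounds

**Theorem 1.** *Let $K=\operatorname{conv}T$ be compact, with $D\ge\sigma$.*

*(a) For every $\rho\ge2\varepsilon$,*
$$\delta_*^2\le4\,\Psi(K,\sigma)\le C\Big\{\mathfrak M\,\log^3\!\big(en+D/\rho\big)+\sigma\,\omega_T(\rho)\Big\}.$$

*(b) Conversely, $\mathfrak M+\sigma\,\omega_T(2\varepsilon)\le C\delta_*^2$.*

See Section 5.5 for the proof. Taking $\rho=2\varepsilon$, the three quantities
$$\delta_*^2,\qquad\Psi(K,\sigma),\qquad\mathfrak M+\sigma\,\omega_T(2\varepsilon)$$
agree up to a factor $C\log^3(en+D/\sigma)$. No symmetry or regularity of $K$ is needed.

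The main step concerns finite subsets of $K$. It shows that one subspace, of dimension close to $k$, removes nearly all of their Gaussian width.

**Proposition 1.** *Let $T_0\subset K$ be finite and non-empty, and let $J\ge1$ be an integer with $|T_0|^2\le2^{2^J}$. There is a subspace $E$ such that*
$$\dim E\le Ck\ell,\qquad\mathcal G(\Pi_{E^\perp}T_0)\le C\sigma\big(kJ\ell^2+J\ell\sqrt{k\,2^J}\big).$$

See Section 5.4 for the proof.

### 3.3 Lattice polytopes

An integer vector satisfies $\|z\|_1\le\|z\|^2$. So if $T\subset\mathbb Z^n$, then
$$\omega_T(\rho)\le\rho^2\,\mathbb E\|g\|_\infty\le\rho^2\sqrt{2\log(2n)},\qquad\text{and}\qquad\omega_T(1/2)=0.$$
Apply Theorem 1(a) with $\rho=\max\{2\varepsilon,1/2\}$. This proves the following.

**Corollary 1.** *If $T\subset\mathbb Z^n$ is finite and $K=\operatorname{conv}T$ has $D\ge\sigma$, then*
$$\Psi(K,\sigma)\le C\big\{\log^3(en+D)+\sigma\sqrt\ell\,\big\}\,\mathfrak M.$$

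In particular, for a 0/1 polytope and $\sigma\le1$, the solution of (5) determines the minimax risk within a factor $C\ell^3$.

## 4 Consequences for estimation

### 4.1 Least squares

Allow the mean $\theta^*$ to lie outside $K$, and define the worst-case regret
$$\operatorname{Reg}(K,\sigma)=\sup_{\theta^*\in\mathbb R^n}\Big\{\mathbb E\|\hat\theta-\theta^*\|^2-\min_{x\in K}\|x-\theta^*\|^2\Big\}.$$
This is at least the worst-case risk of the LSE over $K$.

**Proposition 2.** *Every compact convex set satisfies $\operatorname{Reg}(K,\sigma)\le\Psi(K,\sigma)$. If $K=-K$ and $D>0$, then also $\operatorname{Reg}(K,\sigma)\ge\delta_*^2/5$.*

The upper bound is the usual argument for oracle inequalities [2]; see Appendix A. By Theorem 1, the LSE is therefore nearly minimax whenever $\sigma\omega_T(2\varepsilon)$ is not much larger than $\mathfrak M$. For a symmetric set with $D\ge\sigma$, this condition is also necessary for the regret to be near $\mathfrak M$.

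**Theorem 2.** *(a) Let $K$ be the convex hull of a finite subset of $\mathbb Z^n$. For every $\sigma>0$,*
$$\sup_{\theta^*\in K}\mathbb E\|\hat\theta-\theta^*\|^2\le C\big\{\log^3(en+D)+\sigma\sqrt{\log(en)}\big\}\,\mathfrak M(K,\sigma).$$
*If $D\ge\sigma$, the same bound holds for $\operatorname{Reg}(K,\sigma)$.*

*(b) There is a universal $n_0$ such that, for $n\ge n_0$ and $1\le\sigma\le n^{1/4}$, some polytope $K$ with vertices in $\{0,1\}^n$ satisfies*
$$\sup_{\theta^*\in K}\mathbb E\|\hat\theta-\theta^*\|^2\ge c\,\sigma\sqrt{\log n}\;\mathfrak M(K,\sigma).$$

Part (a) follows from Corollary 1 and Proposition 2 when $D\ge\sigma$. When $D<\sigma$, the risk is at most $D^2$, and (3) applies. Part (b) is proved in Appendix B.

For $\log^{5/2}n\le\sigma\le n^{1/4}$, the largest ratio over 0/1 polytopes thus has the exact order $\sigma\sqrt{\log n}$. At $\sigma=1$, some logarithmic factor is necessary. Part (a) covers all matroid, matching and Birkhoff polytopes. On these the LSE can be computed in polynomial time, given an independence oracle in the matroid case.

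### 4.2 Isotonic regression and total variation

The first application concerns the ordinary isotonic estimator, which has no tuning parameter and does not know the range $V$.

**Corollary 2.** *Fix any partial order on $\{1,\dots,n\}$, and let $\hat\theta$ be the projection of $y$ onto the cone of monotone vectors. Let $K_V$ be the set of monotone vectors with $\max_i\theta_i-\min_i\theta_i\le V$. For all $V\ge\sigma$,*
$$\sup_{\theta^*\in K_V}\mathbb E\|\hat\theta-\theta^*\|^2\le C\log^{7/2}(en)\,\mathfrak M(K_V,\sigma).$$

In particular, this holds for every design in $\mathbb R^d$, with a constant that does not depend on $d$.

Total variation balls are not lattice polytopes. However, a hierarchical decomposition of the graph approximates them by polytopes with few vertices, to which Proposition 1 applies at every noise level.

**Corollary 3.** *For every connected graph on $n$ vertices and all $V,\sigma>0$, the LSE over $K=\{\theta:\sum_{i\sim j}|\theta_i-\theta_j|\le V\}$ satisfies*
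$$\sup_{\theta^*\in K}\mathbb E\|\hat\theta-\theta^*\|^2\le C\log^5(en)\,\mathfrak M(K,\sigma).$$

Both corollaries are proved in Appendix C.

### 4.3 Random design

Let $\mathcal A$ be a countable family of measurable subsets of a space $\mathcal X$, containing $\emptyset$ and $\mathcal X$. Let $\mathcal F=\operatorname{conv}\{\mathbf 1_A:A\in\mathcal A\}$. Define the well-specified minimax risk
$$\mathfrak R_n(\mathcal F)=\inf_{\tilde f}\ \sup_{P_X,\ f\in\mathcal F}\ \mathbb E\|\tilde f-f\|_{L^2(P_X)}^2,$$
where the data are $n$ independent pairs with $X\sim P_X$ and $Y\mid X\sim\operatorname{Bernoulli}(f(X))$.

**Corollary 4.** *Let $(X,Y)$ have any distribution on $\mathcal X\times[0,1]$, and put $R(f)=\mathbb E(f(X)-Y)^2$. Any measurable minimizer $\hat f\in\mathcal F$ of the empirical squared error on $n$ independent pairs satisfies*
$$\mathbb E R(\hat f)-\inf_{f\in\mathcal F}R(f)\le C\log^3(en)\,\mathfrak R_n(\mathcal F).$$

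So for each such class, the well-specified and misspecified minimax rates agree up to logarithms, and empirical risk minimization attains both. No assumption is made on VC dimension or bracketing entropy. See Appendix D for the proof.

## 5 Proofs

By rescaling, we take $\sigma=1$ in this section, so that $\varepsilon=\sqrt k$.

Proposition 1 rests on three lemmas. The first shows that every projection of $B$ has local entropy $O(k)$. The second deduces that the localized width of a polytope inside such a projection is much smaller than its global width $G$, unless $G$ is already near $k$. The third shows that in this situation $G$ can be halved by removing $O(k)$ dimensions.

### 5.1 Local entropy of projections

**Lemma 1.** *For every orthogonal projection $\Pi$ and all $r\ge u\ge2\varepsilon$,*
$$\log M\big(u,\Pi B\cap\mathbb B(r)\big)\le Ck\log(2r/u).\tag{6}$$
*Consequently, every finite non-empty set $\mathcal Z\subset(a\,\Pi B)\cap\mathbb B(r)$, with arbitrary $a,r>0$, satisfies*
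$$\mathcal G(\mathcal Z)\le C\sqrt k\,\big(r+a\sqrt{\log|\mathcal Z|}\big).\tag{7}$$

*Proof.* Suppose that $N\ge2$ points of $K$ are $(\varepsilon/9)$-separated and lie in a ball of radius $\varepsilon$. Fano's inequality gives
$$\mathfrak M\ge\Big(\frac{\varepsilon}{18}\Big)^2\Big(1-\frac{k/2+\log2}{\log N}\Big).$$
Since $\mathfrak M\le\varepsilon^2/676$, it follows that $\log N\le3k$.

We convert this into a covering statement that survives projection. Let $\mathcal N$ be a maximal $\varepsilon$-separated subset of $K$. Let $X\subset8K$ be any finite set for which the translates $x+K+\mathbb B(\varepsilon/2)$, $x\in X$, are disjoint. Then $(X+\mathcal N)/9$ is an $(\varepsilon/9)$-separated subset of $K$ with $|X||\mathcal N|$ points. The balls of radius $\varepsilon$ about the points of $\mathcal N$ cover $K$, and each contains at most $e^{3k}$ of these points. Hence $|X|\le e^{3k}$.

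Take $X$ maximal. Then $8K\subset X+B+\mathbb B(\varepsilon)$. Subtracting this inclusion from itself and dividing by $8$ gives
$$B\subset Y+\tfrac14B+\mathbb B(\varepsilon/4),\qquad Y=(X-X)/8,\qquad|Y|\le e^{6k}.$$
Apply $\Pi$ and iterate $j$ times. We obtain a set $Y_j$ with
$$\Pi B\subset Y_j+4^{-j}\,\Pi B+\mathbb B(\varepsilon/3),\qquad|Y_j|\le e^{6kj}.\tag{8}$$

Now let $\mathcal U$ be a maximal $4r$-separated subset of $\Pi B$, and let $\mathcal V$ be a $u$-separated subset of $\Pi B\cap\mathbb B(r)$. The $|\mathcal U||\mathcal V|$ points $(x+z)/2$, with $x\in\mathcal U$ and $z\in\mathcal V$, belong to $\Pi B$ and are $(u/2)$-separated.

Choose $j=\lceil\log_4(48r/u)\rceil$. By (8), the set $\Pi B$ is covered by $e^{6kj}|\mathcal U|$ balls of radius $4^{1-j}r+\varepsilon/3\le u/4$. Each ball contains at most one of the separated points. Thus $|\mathcal V|\le e^{6kj}$, which proves (6).

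For (7), apply (F3) to $\mathcal Z/a$. Bound the packing numbers by $|\mathcal Z|$ at scales below $2\varepsilon=2\sqrt k$. At larger scales use (6) with radius $2r/a$. ∎

### 5.2 Localized width of a convex hull

**Lemma 2.** *Let $\Pi$ be an orthogonal projection. Let $S\subset\Pi B$ satisfy $0\in S=-S$ and $|S|\le2^{2^J}$, with $J\ge1$. Put $G=\mathcal G(S)$. Then for all $\delta>0$,*
$$\mathcal G\big(\operatorname{conv}S\cap\mathbb B(\delta)\big)\le C\big(\delta\sqrt k+\sqrt{kJG}+J\sqrt{k\,2^J}\big).$$

*Proof.* Take the sets and maps of (F4), and denote the bound there by $\Gamma=CG$. Let $V_j=S_j-S_{j-1}$. Then $V_j\subset2\operatorname{conv}S$ and $|V_j|\le4^{2^j}$.

Fix $x\in\operatorname{conv}S\cap\mathbb B(\delta)$. Write $x$ as a convex combination of points of $S$, and expand each point along its chain. This gives weights $p_{jv}\ge0$ such that
$$x=\sum_{j=1}^J\sum_{v\in V_j}p_{jv}\,v,\qquad\sum_{v\in V_j}p_{jv}=1,\qquad\sum_{j,v}2^{j/2}p_{jv}\|v\|\le\Gamma.\tag{9}$$

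*Sampling.* Put $q_{jv}=\min\{1,J2^{j/2}/\|v\|\}$, with $q_{j0}=1$. These numbers do not depend on $x$. Let $N_{jv}$ be independent Poisson variables with means $p_{jv}/q_{jv}$, and define
$$Z=\sum_{j,v}q_{jv}N_{jv}\,v,\qquad A=\sum_{j,v}q_{jv}N_{jv},\qquad W=\sum_{j,v}2^jN_{jv}.$$
Set $r^2=\delta^2+J\Gamma$ and $H=2^{J+1}+\Gamma/J$. By (9), we have the following three bounds.

- $\mathbb EZ=x$, and $\mathbb E\|Z\|^2=\|x\|^2+\sum p_{jv}q_{jv}\|v\|^2\le r^2$.
- $\mathbb EA=J$ and $\operatorname{var}A=\sum p_{jv}q_{jv}\le J$, so $\mathbb EA^2\le2J^2$.
- Since $1/q_{jv}\le1+\|v\|/(J2^{j/2})$, we have $\mathbb EW\le H$. Also $\operatorname{var}W\le2^J\,\mathbb EW$, so $\mathbb EW^2\le2H^2$.

Hence $U=\max\{\|Z\|/r,\ A/J,\ W/H\}$ satisfies $\mathbb EU^2\le5$.

*Counting.* For $t\in\{1,2,4,\dots\}$, let $\mathcal Z_t$ consist of the vectors $z=\sum q_{jv}n_{jv}v$, with non-negative integers $n_{jv}$, such that
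$$\|z\|\le tr,\qquad\sum q_{jv}n_{jv}\le tJ,\qquad\sum2^jn_{jv}\le tH.$$
This set does not depend on $x$. It contains $0$ and lies in $(2tJ\,\Pi B)\cap\mathbb B(tr)$. Bounding the indicator of the last constraint by $\exp(3tH-3\sum2^jn_{jv})$ and summing over all arrays gives
$$|\mathcal Z_t|\le e^{3tH}\prod_{j=1}^J\big(1-e^{-3\cdot2^j}\big)^{-|V_j|}\le e^{3tH}\exp\Big(2\sum_{j\ge1}(4e^{-3})^{2^j}\Big)\le e^{4tH}.$$
So (7) yields
$$\mathcal G(\mathcal Z_t)\le Ct^{3/2}\sqrt k\,\big(r+J\sqrt H\big).\tag{10}$$

*Averaging.* Let $\tau$ be the smallest $t\in\{1,2,4,\dots\}$ with $U\le t$. Then $Z\in\mathcal Z_\tau$, and $\mathbb P(\tau=t)\le20/t^2$ by Markov's inequality. Since $h_{\mathcal Z_t}\ge0$, every fixed vector $g$ satisfies
$$\langle g,x\rangle=\mathbb E_Z\langle g,Z\rangle\le\sum_t20\,t^{-2}\,h_{\mathcal Z_t}(g).$$
The right side does not involve $x$. Take the supremum over $x$, integrate over $g$, and apply (10). The dyadic series $\sum_tt^{-1/2}$ converges, so the width is at most $C\sqrt k\,(r+J\sqrt H)$. Substituting $r$ and $H$ gives the claim. ∎

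### 5.3 Halving the global width

**Lemma 3.** *Let $\mathcal C\subset\mathbb R^n$ be compact, convex and symmetric, with $G=\mathcal G(\mathcal C)>0$. For every integer $d\ge1$, at least one of the following holds.*

*(i) Some subspace $E\subset\operatorname{span}\mathcal C$ has $\dim E\le4d$ and $\mathcal G(\Pi_{E^\perp}\mathcal C)\le G/2$.*

*(ii) We have $G\le C\ell\,\mathcal G(\mathcal C\cap\mathbb B(\delta))$, where $\delta=G/(\ell\sqrt d)$.*

*Proof.* Work in the span of $\mathcal C$, and suppose that (i) fails. The span then has dimension greater than $4d$. Let
$$\mathcal Q=\{Q=Q^\top:\ 0\preceq Q\preceq I,\ \operatorname{tr}(I-Q)\le d\}.$$
Each $Q\in\mathcal Q$ has at most $4d$ eigenvalues below $3/4$. If $E$ is spanned by the corresponding eigenvectors, then $\|Qx\|\ge\frac34\|\Pi_{E^\perp}x\|$ for all $x$. So (F1) gives $\mathcal G(Q\mathcal C)\ge3G/8$.

Let $\mathcal H$ be the convex set of matrices $\mathbb E[F(g)g^\top]$, where $F$ is measurable with values in $\mathcal C$. Then $\mathcal G(Q\mathcal C)=\sup_{A\in\mathcal H}\operatorname{tr}(QA)$. Since $\mathcal Q$ is compact and convex, the minimax theorem provides $A=\mathbb E[F(g)g^\top]\in\mathcal H$ with
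$$\operatorname{tr}(QA)\ge G/3\qquad\text{for all }Q\in\mathcal Q.\tag{11}$$
Every orthogonal matrix $O$ satisfies $\operatorname{tr}(OA)=\mathbb E\langle O^\top g,F(g)\rangle\le G$. Hence the singular values $s_1\ge s_2\ge\cdots$ of $A$ sum to at most $G$.

Let $Q_0\in\mathcal Q$ project onto the orthogonal complement of the top $d$ right singular vectors of $A$, and put $X=AQ_0g$. By (11),
$$\mathbb E\langle g,X\rangle\ge G/3,\qquad\mathbb E\|X\|^2=\sum_{i>d}s_i^2\le G^2/d.$$
Let $\|\cdot\|_{\mathcal C}$ be the norm with unit ball $\mathcal C$. Since $X=\mathbb E[Ag\mid Q_0g]$, Jensen's inequality and (F5) give $\mathbb E\|X\|_{\mathcal C}^2\le C\ell^2$.

The norm with unit ball $\mathcal C\cap\mathbb B(\delta)$ is $\nu(x)=\max\{\|x\|_{\mathcal C},\|x\|/\delta\}$. By the choice of $\delta$, we have $\mathbb E\nu(X)^2\le C\ell^2$. The Cauchy–Schwarz inequality and (F2) now give
$$G/3\le\mathbb E\big[\nu(X)\,h_{\mathcal C\cap\mathbb B(\delta)}(g)\big]\le C\ell\,\mathcal G(\mathcal C\cap\mathbb B(\delta)).$$
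This is (ii). ∎

### 5.4 Proof of Proposition 1

We may assume $|T_0|\ge2$. Put $S=T_0-T_0\subset B$, so that $|S|\le2^{2^J}$.

We first remove the longest directions. Let $\mathcal E$ be the John ellipsoid of $\operatorname{conv}S$ in its span, so that $\mathcal E\subset\operatorname{conv}S\subset\sqrt n\,\mathcal E$. Suppose that $m$ of its semi-axes have length at least $8\varepsilon$. Then $B$ contains an $m$-dimensional ball of radius $8\varepsilon$ about the origin. By volume comparison, this ball contains at least $4^m$ points that are $2\varepsilon$-separated. So $m\le Ck$ by (6).

Let $\Pi$ project these $m$ axes away. Then $\Pi S\subset\mathbb B(8\varepsilon\sqrt n)$, and hence $\mathcal G(\Pi S)\le8nk$.

Now fix $d=\lceil C_1k\rceil$, where the universal constant $C_1$ is chosen below. Put $G=\mathcal G(\Pi S)$. As long as $G>k$ and Lemma 3(i) holds for $\operatorname{conv}(\Pi S)$, enlarge the kernel of $\Pi$ by the subspace given there. That subspace lies in the range of $\Pi$, so the result is again an orthogonal projection. Each step halves $G$. The process therefore stops within $C\ell$ steps, and the final kernel $E$ has dimension at most $Ck\ell$.

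At termination, either $G\le k$ or Lemma 3(ii) holds. In the second case, Lemma 2 applied to $\Pi S$ gives
$$G\le C_2\Big(G\sqrt{k/d}+\ell\sqrt{kJG}+J\ell\sqrt{k\,2^J}\Big),$$
where $C_2$ does not depend on $C_1$. Take $C_1=4C_2^2$, so that the first term is at most $G/2$. Solving the resulting quadratic inequality in $\sqrt G$ gives
$$G\le C\big(kJ\ell^2+J\ell\sqrt{k\,2^J}\big).$$
This bound also holds when $G\le k$. Finally, $\mathcal G(\Pi T_0)=G/2$. ∎

### 5.5 Proof of Theorem 1

**Part (a).** Let $E$ attain the minimum defining $\Psi$. Splitting each vector along $E$ and $E^\perp$ gives
$$\delta_*^2=\mathcal G(B\cap\mathbb B(\delta_*))\le\delta_*\sqrt{\dim E}+2\,\mathcal G(\Pi_{E^\perp}K)\le\delta_*\sqrt\Psi+\Psi.$$
Hence $\delta_*^2\le4\Psi$.

For the second inequality, put $L=\log(en+D/\rho)$, and let $T_0$ be a maximal $\rho$-separated subset of $T$. A translate of $T_0$ lies in $B\cap\mathbb B(\max\{D,\rho\})$, so (6) gives $\log|T_0|\le CkL$. The smallest admissible $J$ in Proposition 1 therefore satisfies $2^J\le CkL$. Since $k\le676n$, it also satisfies $J\le CL$. The proposition provides a subspace $E$ with
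$$\dim E\le CkL,\qquad\mathcal G(\Pi_{E^\perp}T_0)\le CkL^3.$$
By maximality, $T\subset T_0+\big((T-T)\cap\mathbb B(\rho)\big)$. Using (F1), we obtain
$$\mathcal G(\Pi_{E^\perp}K)=\mathcal G(\Pi_{E^\perp}T)\le CkL^3+\omega_T(\rho).$$
Insert this into (2), and recall that $k\le C\mathfrak M$.

**Part (b).** Let $\theta^*\in K$ and $\Delta=\hat\theta-\theta^*\in B$. Since $\hat\theta$ is a projection, $\|\Delta\|^2\le\langle g,\Delta\rangle$. If $\|\Delta\|>\delta_*$, rescaling $\Delta$ to length $\delta_*$ gives $\delta_*\|\Delta\|\le h_{B\cap\mathbb B(\delta_*)}(g)$. By (F2) and (5), it follows that $\mathbb E\|\Delta\|^2\le4\delta_*^2$.

Thus $\mathfrak M\le4\delta_*^2$ and $\varepsilon\le C\delta_*$. Since $\mathcal G(B\cap\mathbb B(\delta))/\delta$ is non-increasing,
$$\omega_T(2\varepsilon)\le\mathcal G(B\cap\mathbb B(2\varepsilon))\le\delta_*\max\{\delta_*,2\varepsilon\}\le C\delta_*^2.\qquad∎$$

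## 6 Discussion

Up to logarithms, taking a convex hull opens no new gap between the localized Gaussian width and the minimax risk. Any gap is already present among nearby extreme points. This accounts for the contrast between classes built from sets, whose vertices are well separated, and bodies such as $\ell_p$ balls with $1<p<2$, where every boundary point is extreme.

Three questions remain open here.

- For 0/1 polytopes at $\sigma=1$, we have only placed the worst ratio between $\sqrt{\log n}$ and $\log^3n$.
- Our converse concerns the critical radius and, for symmetric sets, the regret. A large oscillation need not make the well-specified risk suboptimal, as a cube with sides much shorter than $\sigma$ shows.
- Our optimality results concern the worst case over $K$. They do not decide when the location-dependent rates of the LSE, of the kind found in [28], are locally optimal.

## Appendix A. Proof of Proposition 2

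For $x\in K$, the projection inequality $\langle y-\hat\theta,x-\hat\theta\rangle\le0$ is equivalent to
$$\|\hat\theta-\theta^*\|^2-\|x-\theta^*\|^2\le2\sigma\langle g,\hat\theta-x\rangle-\|\hat\theta-x\|^2.$$
For any subspace $E$, the right side is at most $\sigma^2\|\Pi_Eg\|^2+2\sigma\langle g,\Pi_{E^\perp}(\hat\theta-x)\rangle$. Its expectation is at most $\sigma^2\dim E+2\sigma\,\mathcal G(\Pi_{E^\perp}K)$. This proves the upper bound.

Now suppose $K=-K$, and put $\Phi(z)=\max_{x\in K}\{2\langle z,x\rangle-\|x\|^2\}$. This function is convex, and $\Phi(0)=0$. The regret at $\theta^*$ equals $\Phi(\theta^*)-\mathbb E[2\langle\theta^*,\hat\theta\rangle-\|\hat\theta\|^2]$.

Draw $\theta^*\sim N(0,\sigma^2I_n)$. Then $\mathbb E[\theta^*\mid y]=y/2$, which has the law of $\sigma g/\sqrt2$. So the average regret is at least
$$\mathbb E\Phi(\sigma g)-\mathbb E\Phi(\sigma g/\sqrt2)\ge(1-2^{-1/2})\,\mathbb E\Phi(\sigma g).$$
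Since $B=2K$, restricting the maximum to $K\cap\mathbb B(\delta_*/2)$ and using (5) gives $\mathbb E\Phi(\sigma g)\ge3\delta_*^2/4$. The lower bound follows. ∎

## Appendix B. Proof of Theorem 2(b)

The example is a 0/1 version of the pyramids in [4, 21]. Put
$$s=\lceil\sigma^2\rceil,\qquad m=\lfloor n/2\rfloor,\qquad N=\lceil\sigma s\sqrt{\log n}\,\rceil.$$
For large $n$, we have $s\le N\le n-m$ and $\lfloor m/s\rfloor\ge n^{1/3}$. Let $K_1$ be the convex hull of the vectors $(\mathbf 1_N,\mathbf 1_A,0)$, where $A\subset\{1,\dots,m\}$ has size $s$. Let
$$K=\operatorname{conv}(\{0\}\cup K_1)=\{tz:\ 0\le t\le1,\ z\in K_1\}.$$
Every $z\in K_1$ has $N\le\|z\|^2\le2N$. Estimating the first $N$ coordinates by their average and the others by zero shows that $\mathfrak M\le\sigma^2+s\le3\sigma^2$.

Take $\theta^*=0$ and let $H=h_{K_1}(g)$. Choose $s$ disjoint groups of size $\lfloor m/s\rfloor$ among the $m$ middle coordinates. Then $H$ is at least $\sum_{i\le N}g_i$ plus the sum of the $s$ group maxima. These maxima are independent, with means at least $c\sqrt{\log n}$ and variances at most $1$. By Chebyshev's inequality and symmetry, $\sigma H\ge cN$ with probability at least $1/4$.

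Work on this event. The LSE $\hat\theta=\hat t\hat z$ maximizes $\sigma\langle g,x\rangle-\|x\|^2/2$ over $K$. Put $t=\min\{1,\sigma H/(2N)\}$. Evaluating at $t$ times a point attaining $H$ shows that the maximum is at least $t\sigma H/2$. The maximum is also at most $\hat t\sigma H$. Therefore $\hat t\ge t/2\ge c$, and
$$\mathbb E\|\hat\theta\|^2\ge cN\ge c\,\sigma^3\sqrt{\log n}.$$
Dividing by $\mathfrak M\le3\sigma^2$ completes the proof. ∎

## Appendix C. Proofs of Corollaries 2 and 3

**Corollary 2.** By scaling and translation, assume $V=1\ge\sigma$ and $\theta^*\in K$, where $K\subset K_1$ is the set of monotone vectors in $[0,1]^n$. (Here $K_1$ denotes $K_V$ with $V=1$.) The identity $\theta=\int_0^1\mathbf 1\{\theta\ge t\}\,dt$ shows that $K$ is a 0/1 polytope. Its diameter is $\sqrt n\ge\sigma$. So Corollary 1 gives $\Psi(K,\sigma)\le C\ell^3\,\mathfrak M(K_1,\sigma)$.

Put $b=\sigma\|g\|_\infty$. All coordinates of $y$ lie in $[-b,1+b]$. Clipping to this interval preserves monotonicity and cannot increase the distance to $y$. Hence the coordinates of $\hat\theta$ lie in the same interval, and
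$$\Delta=\hat\theta-\theta^*\in(1+2b)(K-K).$$
For any subspace $E$, the inequality $\|\Delta\|^2\le\sigma\langle g,\Delta\rangle$ now gives
$$\|\Delta\|^2\le\sigma^2\|\Pi_Eg\|^2+2\sigma(1+2b)\,h_{\Pi_{E^\perp}(K-K)}(g).$$
We have $\mathbb E(1+2b)^2\le C\ell$. The Cauchy–Schwarz inequality and (F2) yield $\mathbb E\|\Delta\|^2\le C\sqrt\ell\,\Psi(K,\sigma)$. ∎

**Corollary 3.** The case $n=1$ is trivial. For $n\ge2$, we use the hierarchical decomposition theorem of Räcke [22], with the bound of Harrelson, Hildrum and Rao [8]. Write $\operatorname{cut}(A)$ for the number of edges leaving a vertex set $A$. The theorem gives a laminar family $\mathcal S$ of at most $2n$ non-empty proper vertex sets with the following property. Every vector $b\perp\mathbf 1$ is the divergence of a flow whose magnitude on each edge is at most
$$\alpha\max_{A\in\mathcal S}\frac{|\langle b,\mathbf 1_A\rangle|}{\operatorname{cut}(A)},\qquad\text{where }\alpha\le C\ell^2\log(e\ell).$$

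Write $K=K_0+\operatorname{span}\{\mathbf 1\}$, where $K_0=K\cap\mathbf 1^\perp$ is compact. Let
$$T_0=\big\{\pm V\,\Pi_{\mathbf 1^\perp}\mathbf 1_A/\operatorname{cut}(A):A\in\mathcal S\big\}\subset K_0.$$
Summation by parts against the flow gives $\langle b,\theta\rangle\le\alpha\,h_{T_0}(b)$ for all $\theta\in K_0$ and $b\perp\mathbf 1$. Thus $K_0\subset\alpha\operatorname{conv}T_0$.

Apply Proposition 1 to $T_0\subset K_0$. Since $|T_0|\le4n$, we may take $2^J\le C\ell$. This gives
$$\Psi(K_0,\sigma)\le C\sigma^2k\,\alpha J\ell^2\le C\sigma^2k\,\ell^5,$$
where $k$ is the effective dimension of $K_0$. The set $K$ contains both $K_0$ and a line, so $\sigma^2k\le C\,\mathfrak M(K,\sigma)$. Finally, the LSE splits along $\mathbf 1$ and $\mathbf 1^\perp$. By Proposition 2, its risk is at most $\sigma^2+\Psi(K_0,\sigma)$. ∎

## Appendix D. Proof of Corollary 4

For $x=(x_1,\dots,x_n)$, let $K_x=\{(f(x_i))_{i\le n}:f\in\mathcal F\}$. This is a 0/1 polytope of diameter $\sqrt n$. Put $M_*=\max_x\mathfrak M(K_x,1)$; the maximum is over finitely many polytopes. We show that the excess risk is at most $C\ell^3M_*/n$, and that $\mathfrak R_n(\mathcal F)\ge cM_*/n$.

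**Upper bound.** We use the offset argument of [13]. Write $P$ and $P_n$ for the population and empirical averages, and let $R_*=\inf_{\mathcal F}R$. Choose $f_0\in\mathcal F$ with $R(f_0)\le R_*+\eta$. For $f\in\mathcal F$, put
$$u_f=f-f_0,\qquad L_f=(f(X)-Y)^2-(f_0(X)-Y)^2.$$
By convexity of $\mathcal F$,
$$P_nL_{\hat f}\le-P_nu_{\hat f}^2,\qquad Pu_f^2\le2\big(R(f)-R_*+\eta\big).$$
The first is the projection inequality. The second follows from $R((f+f_0)/2)\ge R_*$. Together they give
$$R(\hat f)-R_*\le\sup_{f\in\mathcal F}\Big\{2(P-P_n)L_f-\tfrac12(P+P_n)u_f^2\Big\}+3\eta.$$

Symmetrize with independent signs $\xi_i$. The loss $L_f$ is a $2$-Lipschitz function of $u_f(X)$, so the contraction inequality with an additive offset [14] applies. Letting $\eta\to0$, we obtain
$$\mathbb ER(\hat f)-R_*\le\frac2n\,\max_x\ \mathbb E\sup_{z\in K_x-K_x}\Big\{4\langle\xi,z\rangle-\tfrac12\|z\|^2\Big\}.$$
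By Jensen's inequality we may replace $\xi$ by $\sqrt{\pi/2}\,g$. Splitting along a subspace as in Appendix A bounds the expectation by $C\Psi(K_x,1)$. By Corollary 1, this is at most $C\ell^3M_*$.

**Lower bound.** Let $x$ attain $M_*$, and let $P_X$ be its empirical distribution. Neykov's theorem [16] gives $\mathfrak M(K_x,1)\le Cr_*^2$. Here $r_*$ is the supremum of the radii $r$ for which some ball of radius $r$, centered in $K_x$, contains at least $e^{r^2}$ points of $K_x$ that are $(r/c_0)$-separated, and $c_0$ is a universal constant. Choose such a radius with $r^2\ge cM_*$. Let $f_1,\dots,f_N\in\mathcal F$ realize these points, and let $f_0\in\mathcal F$ realize the center.

Since $\mathcal F$ contains the constant $1/2$, the functions $\tilde f_j=2/5+f_j/5$ belong to $\mathcal F$. They take values in $[2/5,3/5]$. The Kullback–Leibler divergence from the sample law under $\tilde f_j$ to that under $\tilde f_0$ is at most $r^2/6$. For distinct $i,j\ge1$, the distance between $\tilde f_i$ and $\tilde f_j$ in $L^2(P_X)$ exceeds $r/(5c_0\sqrt n)$.

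If $r^2\ge3$, Fano's inequality gives $\mathfrak R_n(\mathcal F)\ge cr^2/n\ge cM_*/n$. Otherwise $M_*\le C$, and a two-point bound for constant functions gives $\mathfrak R_n(\mathcal F)\ge c/n\ge cM_*/n$. ∎
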